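\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{latexsym}

\newtheorem{theorem}{Theorem}

\newenvironment{example}
{\smallskip\noindent{\bf Example\/}.}{\smallskip\par}
\newenvironment{remarks}
{\smallskip\noindent{\bf Remarks\/}.}{\smallskip\par}
\newenvironment{proof}
{\noindent{\it Proof\/}.}{{\hfill $\Box$}\smallskip\par}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\ida}{{\mathfrak a}}

\title{Corank of topologically equivalent singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Arnold asked whether the corank of a critical point is a topological invariant. This is true in at most three variables. A counterexample in a very large, unspecified number of variables was found recently with the help of a computer. We show that for every $n\ge 13$ there are two topologically equivalent isolated hypersurface singularities in $\CC^n$ of coranks $n-2$ and $n$, with multiplicities 2 and 3. In particular, the known invariance of the corank modulo 2 does not extend to the corank modulo 4.
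\end{abstract}

\section*{Introduction}
The corank of a germ $f:(\CC^n,0)\to(\CC,0)$ with a critical point at the origin is the corank of its Hessian matrix. Two germs are topologically equivalent if a germ of a homeomorphism of $(\CC^n,0)$ takes the zero set of one to the zero set of the other. In 1975 V.~Arnold asked whether topologically equivalent germs have equal coranks \cite[Problem 1975-14]{Ar}. This contains the first case of Zariski's multiplicity problem: can a double point be topologically equivalent to a point of higher multiplicity?

For $n\le 3$ the corank is invariant (the case $n=3$ is due to A.~Fernandes, Z.~Jelonek and J.~E.~Sampaio, see \cite{Sam}). In \cite{Sam} it was proved that the parity of the corank is invariant for all $n$. On the other hand, \cite{O1} gives topologically equivalent quasihomogeneous polynomials of multiplicities 2 and 3. Their number of variables is very large. It is extracted from an integer matrix with 868 rows whose rank is certified by a computer, and the difference of the coranks is divisible by 4. The example in $\CC^4$ constructed in \cite{O2} has multiplicities 4 and 5 and therefore does not bear on the corank.

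For $n\ge 4$, two isolated singularities with isomorphic integral Seifert forms are topologically equivalent \cite{Du, Ka}. The signatures of the Seifert form of a quasihomogeneous singularity are expressed by products of cotangents. The construction of \cite{O1} is based on the identity
\begin{equation}\label{triple}
\cot\theta=\cot 3\theta\cdot\cot\left(\frac{\pi k}{6}-\theta\right)\cdot\cot\left(\frac{\pi k}{6}+\theta\right),\qquad \gcd(k,6)=1 .
\end{equation}
In the presence of a cube, it permits one to replace the weights $q,\frac12,\frac12$ by $3q,\frac13-q,\frac13+q$ without changing the signatures. This replacement does change the characteristic polynomial of the monodromy. In \cite{O1} a great many replacements are combined so that the changes cancel. Then two tensor squares and strong approximation produce an integral isometry.

We shall show that Arnold's question has a negative answer for every $n\ge 13$, with coranks $n-2$ and $n$ (Theorem~\ref{main}). From \cite{O1} we take the identity (\ref{triple}), the addition of pure powers, and the idea of combining real structures with strong approximation. However, we apply (\ref{triple}) only once, to the polynomials
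\begin{equation}\label{seeds}
\begin{array}{rcl}
f&=&(x_1^6x_2+x_2^m)+x_3^{3m}+x_4^2+x_5^2+x_6^3,\\[2pt]
g&=&(x_1^3x_2+x_2^2x_3+x_3^m)+(x_4^2x_5+x_5^{3m})+x_6^3 .
\end{array}
\end{equation}
The difference between their characteristic polynomials is compensated by two non-quasihomogeneous singularities in six variables with a common tangent cone. No tensor squares are needed: the obstruction to an integral isometry can be computed from roots of the monodromy transformations of the summands in (\ref{seeds}), and it vanishes. The cases $4\le n\le 12$ remain open.

%%%%%%%%%%%%%%%%%%%%%%
\section{Invariants of Seifert forms}\label{Sect:Inv}
Let $\varphi$ be a germ in $n$ variables with an isolated critical point. Denote by $H_\varphi$ the reduced homology of its Milnor fibre in degree $n-1$, by $h$ the monodromy, and by $L$ the Seifert form. We choose the sign of $L$ so that its matrix in a distinguished basis is triangular with ones on the diagonal. Then, for a sum of germs in different variables, the triple $(H,L,h)$ is the tensor product of the triples of the summands \cite{Sak}. For $\varphi=x^2$ one has $H=\ZZ$, $L=(1)$, $h=-1$. With a suitable choice between $h$ and $h^{-1}$,
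\begin{equation}\label{sym}
L(y,x)=(-1)^nL(x,hy).
\end{equation}
Thus $h$ is an isometry which is determined by $L$. In what follows $h$ always has finite order, and $H_\lambda$ is its eigenspace with the eigenvalue $\lambda$.

A {\em real structure} is an involution $c$ of $H$ such that $L(cx,cy)=L(y,x)$. It satisfies $chc=h^{-1}$. If $\varphi$ has real coefficients, complex conjugation induces a real structure. Real structures can be tensored. We use the following invariants of $(H,L,h,c)$ and of its $c$-invariant orthogonal summands.

\smallskip
1) The divisor of the characteristic polynomial is the element $r=\sum\dim H_\lambda\cdot\langle\lambda\rangle$ of the group ring of the group of roots of unity. We put $\Lambda_a=\sum_{\lambda^a=1}\langle\lambda\rangle$, so that $\Lambda_a\Lambda_b=\gcd(a,b)\Lambda_{{\rm lcm}(a,b)}$.

\smallskip
2) The spaces $H_\lambda\subset H\otimes\CC$ are orthogonal for the form $L(\bar x,y)$. By (\ref{sym}), on each of them this form is a Hermitian form multiplied by a root of unity. Hence it has a diagonal matrix whose entries $\theta_j$ are roots of unity. For odd $k$ put $\sigma_k=\sum\theta_j^k$. By Fourier inversion, to know all $\sigma_k$ is the same as to know the signatures of all these Hermitian forms. Both $r$ and $\sigma_k$ are additive and multiplicative. If $\varphi$ is quasihomogeneous of degree 1 with weights $w_i$, then the $\theta_j$ are the numbers $\exp\pi i(\alpha-\frac n2)$, where $\alpha\in(0,n)$ runs through the spectrum \cite{St}, \cite[Theorem 6.5]{Ne}. Therefore
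\begin{equation}\label{sigma}
\sigma_k(\varphi)=\prod_{i=1}^n\frac{\sin(\pi k(1-w_i)/2)}{\sin(\pi kw_i/2)}\,.
\end{equation}
The right hand side is an entire function of $k$. If $kw_i\notin\ZZ$, the $i$th factor is equal to $\sin(\pi k/2)\cot(\pi kw_i/2)$. It has a simple zero if $kw_i$ is an odd integer and a simple pole if $kw_i$ is an even integer.

\smallskip
3) The form $Q(x,y)=L(cx,y)$ is symmetric and non-degenerate, and $h$ is self-adjoint with respect to it. Let $\QQ^{ab}$ be the field generated by all roots of unity. Let $\Gamma$ be its multiplicative group modulo squares, written additively. Rational numbers and roots of unity are trivial in $\Gamma$. Taking the eigenspaces over $\QQ^{ab}$, put
$$
\delta=\sum_\lambda\det(Q|H_\lambda)\cdot\langle\lambda\rangle .
$$
This is a divisor with coefficients in $\Gamma$. It is additive, $2\delta=0$, and
\begin{equation}\label{Leibniz}
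\delta(H\otimes H')=r(H')\,\delta(H)+r(H)\,\delta(H').
\end{equation}

4) Suppose that $h^N=1$ with $N$ odd and square free, and let $\ell$ be a prime divisor of $N$. The operator $h^{N/\ell}$ defines an action of $\ZZ/\ell$ on the $\ell$-adic completion $H\otimes\ZZ_\ell$. This module is a sum of trivial modules, regular modules and modules $I=\ZZ_\ell[\zeta_\ell]$ (see \cite[\S 34]{CR}). We call $H$ {\em even at} $\ell$ if there are no summands $I$, and {\em odd at} $\ell$ if there are no trivial summands. In terms of Tate cohomology this means that $\widehat H^1=0$ and $\widehat H^0=0$ respectively. Since $I\otimes I$ is the sum of a trivial and a free module, parities add under tensor products.

Let $\ZZ/\ell$ act on a finite complex $Y$. Assume that the reduced $\ZZ_\ell$-homology groups of $Y$ and of the fixed point set are free and concentrated in degrees $a$ and $b$ respectively ($b=-1$ for the empty set). The relative chain complex consists of free modules. Hence the Tate cohomologies of the two homology groups coincide up to a shift by $a-b$, and $\widetilde H_a(Y)$ has the parity of $a-b$. For a quasihomogeneous polynomial this is the parity of the number of weights whose denominator is divisible by $\ell$. (Pairs of squares can be omitted.)

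%%%%%%%%%%%%%%%%%%%%%%
\section{Sums of chain polynomials}
For a chain polynomial $x_1^{a_1}x_2+\ldots+x_{n-1}^{a_{n-1}}x_n+x_n^{a_n}$ with all $a_j\ge2$ let
$$
\Delta(s)=(1-s)^{(-1)^n}\prod_{j=1}^n\left(1-s^{a_j\cdots a_n}\right)^{(-1)^{j-1}} .
$$
This is a polynomial with simple roots whose degree is the Milnor number $\mu$, and $\Delta(s)=(-1)^{n-1}s^\mu\Delta(1/s)$. The following was conjectured by P.~Orlik and R.~Randell \cite{OR} and proved by U.~Varolgunes \cite{Va}: there is a basis $e_0,\ldots,e_{\mu-1}$ of $H$ such that $L(e_i,e_j)$ is the coefficient of $s^{j-i}$ in the power series $1/\Delta(s)$. (Such a matrix is congruent to its transpose and to its inverse, so the choice of conventions does not matter.)

For a chain polynomial we use the real structure $ce_i=e_{\mu-1-i}$. Identify $H$ with $\ZZ[s]/(\Delta)$ by $e_i\mapsto s^i$. The residue theorem gives
$$
Q(x,y)=(-1)^{n-1}\sum_{\Delta(\xi)=0}\frac{x(\xi)y(\xi)}{\Delta'(\xi)}\,,\qquad (cx)(s)=s^{\mu-1}x(1/s).
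$$
Together with (\ref{sym}) this implies $h=s^{-\mu}$. Thus multiplication by $s$ is a root of the inverse monodromy, and $Q$ is diagonal in its eigenbasis.

For a root of unity $\xi\ne1$ let $[\xi]\in\Gamma$ be the class of $1-\xi$, and let $[1]=0$. Then
$$
[\xi^{-1}]=[\xi],\qquad\sum_{\lambda^a=\xi}[\lambda]=[\xi].
$$
The class of $\Delta'(\xi)$ is $[\xi]+\sum_j[\xi^{a_j\cdots a_n}]$. Therefore
\begin{equation}\label{chain}
r=\sum_{\Delta(\xi)=0}\langle\xi^{\mu}\rangle,\qquad
\delta=\sum_{\Delta(\xi)=0}\Big([\xi]+\sum_{j=1}^n[\xi^{a_j\cdots a_n}]\Big)\langle\xi^{\mu}\rangle .
\end{equation}

\begin{theorem}\label{theo1}
Let $m\equiv5\bmod 6$ be a prime, let $f$ and $g$ be the polynomials {\rm(\ref{seeds})}, and put $R=(5m-1)\Lambda_{3m}+\Lambda_m-1$. Then the following statements hold:
\begin{itemize}
\item[{\rm 1)}] $r(f)=(\Lambda_3-1)R$ and $r(g)=(\Lambda_3-1)(R+4\Lambda_m)$.
\item[{\rm 2)}] $\delta(f)=\delta(g)$.
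\item[{\rm 3)}] $\sigma_k(f)=\sigma_k(g)$ for all odd $k$, and both vanish if $3\,|\,k$.
\item[{\rm 4)}] $H_f$ and $H_g$ are odd at $3$ and at $m$.
\end{itemize}
\end{theorem}

\begin{proof}
Denote the summands by
$$
X=x_1^6x_2+x_2^m,\quad U=x_3^{3m},\quad Y=x_1^3x_2+x_2^2x_3+x_3^m,\quad D=x_4^2x_5+x_5^{3m}.
$$
Their Milnor numbers are $5m+1$, $3m-1$, $5m-1$, $3m+1$, and their polynomials $\Delta$ are
$$
\frac{(1-s)(1-s^{6m})}{1-s^m},\quad\frac{1-s^{3m}}{1-s},\quad
\frac{(1-s^m)(1-s^{6m})}{(1-s)(1-s^{2m})},\quad(1-s)(1+s^{3m}).
$$
Let $\zeta$ run through the $m$th roots of unity and $\eta$ through the two primitive cube roots. Apart from $\xi=1$ for $X$ and $D$, the roots $\xi$ and their powers $\xi^\mu$ are
$$
\begin{array}{ll}
X:\ -\zeta\mapsto\zeta,\ \ \pm\eta^{-1}\zeta\mapsto\eta\zeta; &
U:\ \lambda\mapsto\lambda^{-1}\ \ (\lambda^{3m}=1,\ \lambda\ne1);\\[2pt]
Y:\ \pm\eta\zeta\mapsto\zeta^{-1},\ \ \zeta\mapsto\zeta^{-1}\ (\zeta\ne1);\quad &
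D:\ -\lambda\mapsto\lambda\ \ (\lambda^{3m}=1).
\end{array}
$$
Hence
$$
r(X)=1-\Lambda_m+2\Lambda_{3m},\quad r(U)=\Lambda_{3m}-1,\quad r(Y)=5\Lambda_m-1,\quad r(D)=1+\Lambda_{3m}.
$$
One has $r(X)r(U)=R$ and $r(Y)r(D)=R+4\Lambda_m$. This gives 1).

By (\ref{chain}), the coefficients of the divisors $\delta$ are as follows.
$$
\begin{array}{c|cccc}
 & X & U & Y & D\\ \hline
\langle\zeta\rangle & [-\zeta] & [\zeta] & [\zeta^6]+[\zeta^2]+[\zeta] & [-\zeta]\\
\langle\eta\zeta\rangle & [\eta\zeta^2]+[\eta] & [\eta\zeta] & 0 & [-\eta\zeta]
\end{array}
$$
By (\ref{Leibniz}), modulo multiples of $\Lambda_3$ the divisor $\delta(X+U)-\delta(Y+D)$ is equal to
\begin{equation}\label{diff}
\delta(X)+\delta(Y)+(1+\Lambda_m)\big(\delta(U)+\delta(D)\big).
\end{equation}
The coefficient of $\langle\lambda\rangle$ in $\delta(U)+\delta(D)$ is $[\lambda^2]$. After multiplication by $\Lambda_m$ it becomes $[\lambda^{2m}]$, which is $0$ for $\lambda=\zeta$ and $[\eta]$ for $\lambda=\eta\zeta$. So the coefficient of $\langle\zeta\rangle$ in (\ref{diff}) is $[\zeta^6]+[\zeta^2]$. The coefficient of $\langle\eta\zeta\rangle$ is $[\eta\zeta^2]+[\eta^2\zeta^2]$, which is again $[\zeta^6]+[\zeta^2]$. Thus (\ref{diff}) is a multiple of $\Lambda_3$. All such multiples are annihilated by $r(x_6^3)=\Lambda_3-1$, because $(\Lambda_3-1)\Lambda_3=2\Lambda_3$. Since $r(X+U)\equiv r(Y+D)\bmod2$, statement 2) follows from (\ref{Leibniz}).

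Put $q=\frac{m-1}{6m}$. The weights of $f$ and of $g$ are
$$
q,\ \frac1m,\ \frac1{3m},\ \frac12,\ \frac12,\ \frac13\qquad\mbox{and}\qquad
\frac13-q,\ 3q,\ \frac1m,\ \frac13+q,\ \frac1{3m},\ \frac13 .
$$
Their denominators are $3m,m,3m,2,2,3$ and $m,m,m,3m,3m,3$. This gives 4).

One has $\sigma_k(x_6^3)=2\cos(\pi k/6)$, which vanishes if $3\,|\,k$. If $k$ is prime to $6m$, then $\sigma_k(f)=\sigma_k(g)$ by (\ref{sigma}) and by (\ref{triple}) with $\theta=\pi kq/2$. Finally let $k$ be prime to 6 and divisible by $m$. Only the weights with denominator $m$ give zeros or poles in (\ref{sigma}). The weight $\frac1m$ gives a zero. The numerators $\frac{m+1}6$ and $\frac{m-1}2$ of $\frac13-q$ and $3q$ have opposite parities, so these weights give one zero and one pole. Hence $\sigma_k(f)=\sigma_k(g)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Singularities with a common tangent cone}
We use series of singularities of the kind studied by I.~N.~Iomdin and D.~Siersma \cite{Io, Si}, with a separate exponent for each singular line of the tangent cone. (A redistribution of exponents also underlies the plane curves with isomorphic Seifert forms in \cite{DM}.) The transversal singularities are $\phi_j=u^2+\psi_j$, where
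$$
\psi_0=v_1v_2+v_3v_4,\qquad\psi_1=v_1^3+v_2^3+v_3v_4,\qquad\psi_2=v_1^3+v_2^3+v_3^3+v_4^3 .
$$
The Milnor number of $\psi_j$ is $4^j$, and
\begin{equation}\label{psi}
r(\psi_j)=1+\frac{4^j-1}3\Lambda_3,\qquad\sigma_k(\psi_j)=3^j\quad\mbox{for }\gcd(k,6)=1 .
\end{equation}
The discrepancy between $4^j$ and $3^j$ will allow us to change $r$ without changing these $\sigma_k$.

\begin{theorem}\label{theo2}
Fix an odd multiple $d$ of $3$, a set $S$ with at most $\lfloor d/25\rfloor^5$ elements, and numbers $j_P\in\{0,1,2\}$, $P\in S$. For every choice of odd exponents $K_P>d$ there is a real polynomial $G$ in six variables, of multiplicity $d$ and with an isolated critical point, which has an orthogonal decomposition
$$
H_G\otimes\ZZ[{\textstyle\frac12}]=E\oplus\bigoplus_{P\in S}E(j_P,K_P)
$$
invariant under the monodromy and complex conjugation. Here $E$ does not depend on the exponents, $E(j,K)$ depends only on $j$ and $K$, and the following statements hold:
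\begin{itemize}
\item[{\rm 1)}] $r(E)=1+\kappa\Lambda_d$, where $\kappa=\frac{(d-1)^6-1}{d}-\sum_P4^{j_P}$.
\item[{\rm 2)}] $r(E(j,K))=\Lambda_K\, r(\psi_j)$, and $\sigma_k(E(j,K))=3^j\sigma_k(E(0,K))$ for $k$ prime to $6$.
\item[{\rm 3)}] If $d$ and all $K_P$ divide an odd square free number $N$, then $h^N=1$ and $H_G$ is even at all prime divisors of $N$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $b=\lfloor d/25\rfloor$ and identify $S$ with a subset of $\{1,\ldots,b\}^5$ in an affine chart of $\PP^5$. Arbitrary 4-jets at the points of $S$ can be interpolated by polynomials of degree less than $5b$ in each variable, and thus of total degree less than $d$. Hence the ideal sheaf $\bigcap_P\mm_P^5$ is $d$-regular, and so it is generated by forms of degree $d$. By Bertini's theorem there is a real form $F$ of degree $d$ whose 4-jet at each $P$ is $\phi_{j_P}$ and such that the hypersurface $Z=\{F=0\}\subset\PP^5$ has no other singular points. We fix $F$. For each exponent $K$ which occurs, choose a real form $F_K$ of degree $K$ whose 4-jet at $P$ is 1 if $K_P=K$ and 0 otherwise. Let
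$$
G=F+\sum_KF_K .
$$

Blow up the origin, and let $z$ be a local equation of the exceptional divisor $\PP^5$. Outside $S$ the total transform of $\{G=0\}$ has normal crossings. Near $P$, with $j=j_P$ and $K=K_P$, one has $G=z^d(\phi_j+z^{K-d}+\ldots)$, where the omitted terms lie in $(u,v_1,\ldots,v_4)^5$. The Jacobian ideal $J$ of $\phi_j$ satisfies $\mm^5\subset\mm^2J$. By finite determinacy with the parameter $z$, a real change of the coordinates $u$, $v_i$ gives
\begin{equation}\label{model}
G=z^d\phi_j(u,v)+z^K .
\end{equation}
In particular the critical point of $G$ is isolated.

Choose small balls $B_P$ in these coordinates $(u,v)$. A much smaller Milnor sphere is the union of tubes $\Sigma_P\cong S^1\times B_P$ and of the closure $\Sigma_0$ of their complement. Correspondingly the page $V=\{\arg G=0\}$ is the union of pieces $V_P$ and $V_0$. From now on homology is taken with coefficients in $\ZZ[\frac12]$.

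On $\Sigma_0$ the function $G$ is, after rescaling, $C^1$-close to $F$. Zero is a regular value of $F$ on $\Sigma_0$ and on its boundary. Therefore over $\Sigma_0$ the Milnor fibration of $G$ is isotopic to that of $F$ through fibrations given by real polynomials. So $E=H_5(V_0)$, with its linking form, monodromy and conjugation, does not depend on the exponents. The space $V_0$ is a $d$-fold cyclic covering of $\PP^5\setminus(Z\cup\bigcup B_P)$, and the monodromy generates the covering group.

The intersection $V_0\cap V_P$ is fibred by $\arg z$ over the circle. The fibre is the Milnor fibre of $\phi_j$, and the monodromy is $h_{\phi_j}^{-d}$. It acts on $H_4$ as $-1$, since $d$ is an odd multiple of 3. Hence $\arg z$ induces an isomorphism of $H_*(V_0\cap V_P)$ with $H_*(S^1)$.

On the set $\{z\ne0\}$, multiplication of the coordinates $u$, $v_i$ by suitable powers of $z$ turns (\ref{model}) into
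$$
W=zu^2+z^K+\psi_j(v).
$$
This is a quasihomogeneous polynomial with an isolated critical point. The orbits of its $\RR_+$-action identify $\Sigma_P$, together with its fibration, with the complement of a neighbourhood of $\{z=0\}$ in the Milnor sphere of $W$. Thus $V_P$ is, up to a collar, the variety $\{W=1,\ z\ne0\}$. Consider the involution $u\mapsto-u$. The quotient of this variety is $\CC^*\times\CC^4$ with the coordinates $(z,v)$, so the invariant homology is that of the circle. The involution acts trivially on the homology of the divisor $\{W=1,\ z=0\}=\CC\times\{\psi_j=1\}$. By the Gysin sequence the anti-invariant homology of $V_P$ coincides with that of the Milnor fibre of $W$. It is
\begin{equation}\label{block}
E(j,K)=H^-_{zu^2+z^K}\otimes H_{\psi_j}\,,
\end{equation}
placed in degree 5. For the singularity $zu^2+z^K$ one has $r=1+\Lambda_K$. Its invariant part corresponds to the form $u\,du\wedge dz$ and has the eigenvalue 1. Hence $r(H^-_{zu^2+z^K})=\Lambda_K$.

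It follows that $H_*(V_P,V_0\cap V_P)$ is concentrated in degree 5, where it equals $H_5(V_P)$. The exact sequence of the pair $(V,V_0)$ now shows that $\widetilde H_*(V_0)$ is concentrated in degree 5 and that $H_5(V)=H_5(V_0)\oplus\bigoplus H_5(V_P)$. Every 5-cycle in $\Sigma_P$ bounds in $\Sigma_P$. Therefore the sum is orthogonal. For the same reason the Seifert form on $H_5(V_P)$ can be computed inside $\Sigma_P$, and so it is the restriction of the Seifert form of $W$ to (\ref{block}). With (\ref{psi}) this proves 2).

The sets $B_P\setminus Z$ and $\partial B_P\setminus Z$ have Euler characteristic zero. Thus
$$
\chi(V_0)=d\,\chi(\PP^5\setminus Z)=1-(d-1)^6+d\sum_P4^{j_P}=-d\kappa .
$$
Since $\ZZ/d$ acts freely on $V_0$, the Lefschetz formula gives 1).

By Section~\ref{Sect:Inv}, $E$ is even at the primes dividing $d$ (here $a=5$, $b=-1$). For the other primes the action on $E$ is trivial. The module $E(j,K)$ is a direct summand of $H_W\otimes\ZZ[\frac12]$, and the weights of $W$ come in pairs with equal denominators. This proves 3).
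\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Integral isometries}

\begin{theorem}\label{theo3}
Let $H_1$ and $H_2$ be the Milnor lattices of two singularities in the same even number of variables, equipped with real structures. Let $h^N=1$ on both of them, with $N$ odd and square free. Assume that:
\begin{itemize}
\item[{\rm a)}] the invariants $r$, $\sigma_k$ and $\delta$ of $H_1$ and $H_2$ coincide;
\item[{\rm b)}] at each prime divisor of $N$ they are both even or both odd;
\item[{\rm c)}] the multiplicity $\nu(a)$ of a primitive $a$th root of unity in $r$ satisfies $\nu(a)\ne\nu(a\ell)$ whenever $\ell$ is a prime and $a\ell\,|\,N$;
\item[{\rm d)}] the Hermitian form on the eigenspace of $\lambda$ is indefinite whenever $\lambda^N=1$.
\end{itemize}
Let $p\equiv1\bmod4N$ be a prime. Then the Seifert forms on $M_i=H_i\otimes H_{w^p}$, $i=1,2$, are isomorphic over $\ZZ$.
\end{theorem}

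\begin{proof}
Denote the monodromy of $M_i$ by $t$. For $a\,|\,N$ put $\mathcal O_a=\ZZ[t]/(\Phi_{ap})$, where $\Phi_{ap}$ is the cyclotomic polynomial. Let $k_a$ be its field of fractions, with the involution $\bar t=t^{-1}$. The space $M_i\otimes\QQ$ is an orthogonal sum of $k_a$-vector spaces $W_{i,a}$ of dimension $\nu(a)$. On $W_{i,a}$ one has $L={\rm Tr}_{k_a/\QQ}\,\beta$ for a unique sesquilinear form $\beta$, antilinear in the first argument. By (\ref{sym}) the form $(1-t)\beta$ is Hermitian. Isometries commute with $t$, so they have a determinant on each $W_{i,a}$.

We first prove the following statement for every prime $\ell$.

\smallskip
$(\ast)$ {\em The lattices $M_1\otimes\ZZ_\ell$ and $M_2\otimes\ZZ_\ell$ are isometric. Every collection of elements $x_a\in\mathcal O_a\otimes\ZZ_\ell$ with $x_a\bar x_a=1$ is the collection of the determinants of an isometry of $M_1\otimes\ZZ_\ell$.}
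\smallskip

Let $\ell\ne p$. If $\ell\nmid N$, then $H_i\otimes\ZZ_\ell$ is the sum of $\nu(a)$ copies of $\ZZ_\ell[h]/(\Phi_a)$ for each $a$. If $\ell\,|\,N$, the ring $\ZZ_\ell[h]/(h^N-1)$ is a product of group rings of $\ZZ/\ell$ over unramified extensions of $\ZZ_\ell$. Each of them is a fibre product of two discrete valuation rings over their residue field and has the same three kinds of indecomposable lattices as in Section~\ref{Sect:Inv}. By b), for each $a\,|\,(N/\ell)$ the module $H_i\otimes\ZZ_\ell$ contains $\min(\nu(a),\nu(a\ell))$ summands $\ZZ_\ell[h]/(\Phi_a\Phi_{a\ell})$. The remaining $|\nu(a)-\nu(a\ell)|$ summands for this $a$ are all equal to $\ZZ_\ell[h]/(\Phi_a)$ or all equal to $\ZZ_\ell[h]/(\Phi_{a\ell})$. By c) and d) both numbers are positive. Thus the modules $M_i\otimes\ZZ_\ell$ are isomorphic. They are sums of the rings $\ZZ_\ell[t]/(\Psi)$ with $\Psi=\Phi_{ap}$, $\Phi_{a\ell p}$ or $\Phi_{ap}\Phi_{a\ell p}$.

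Call a unimodular form on such a module admissible if $L(y,x)=-L(x,ty)$. Any two admissible forms $L$, $L'$ are isometric. Indeed, $L'(x,y)=L(x,\gamma y)$, where $\gamma$ is a unit of the endomorphism ring which is self-adjoint with respect to $L$. One has to write $\gamma=\omega^*\omega$. The central element $\zeta=t^N$ has the property that $\zeta-\zeta^*$ is a unit. So, modulo the radical, the involution either exchanges two simple factors or acts non-trivially on the centre of a simple factor. Non-degenerate Hermitian forms over a finite field are classified by their rank, so $\omega$ exists modulo the radical. It lifts by successive approximation: for $\theta=\zeta/(\zeta-\zeta^*)$ and $\alpha^*=\alpha$ one has $(1+\theta\alpha)^*(1+\theta\alpha)=1+\alpha+\theta\theta^*\alpha^2$.

Each ring $\ZZ_\ell[t]/(\Psi)$ carries an admissible form. Namely, the functional $\tau(x)=\sum_{\Psi(\xi)=0}\xi^{\deg\Psi/2-1}x(\xi)/\Psi'(\xi)$ defines a perfect pairing and satisfies $\tau(\bar x)=-\tau(x)$. One takes $\tau(t^{-1/2}\bar xy)$, which makes sense because $t$ has odd order. By the uniqueness just proved, the decomposition of $M_1\otimes\ZZ_\ell$ into these rings can be chosen orthogonal. On each summand, multiplication by $y/\bar y$ is an isometry for every unit $y$. The ring $\mathcal O_a\otimes\ZZ_\ell$ is unramified over the fixed ring of the involution, so each $x_a$ has the form $y/\bar y$ with a unit $y$. This proves $(\ast)$ for $\ell\nmid Np$. For $\ell\,|\,N$, units lift from each of the two components of $\ZZ_\ell[t]/(\Phi_{ap}\Phi_{a\ell p})$. Such a summand realizes either of the determinants $x_a$, $x_{a\ell}$, and the other one is then corrected on a summand with one component.

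Let $\ell=p$. The ring $\ZZ_p$ contains the $N$th roots of unity, and $H_i\otimes\ZZ_p$ is the sum of the eigenlattices of $h$. For $\lambda\ne1$ the eigenlattices of $\lambda$ and $\lambda^{-1}$ are isotropic and dual to each other. By (\ref{sym}) the form on their sum is determined by the rank. After tensoring with $H_{w^p}$, any automorphism of the first module extends to an isometry of the sum. On the eigenlattice of $\lambda=1$ the form is symmetric and unimodular. Its determinant is that of the lattice $\ker(h-1)\subset H_i$, which is a product of $\pm1$ and of prime divisors of $N$. By quadratic reciprocity it is a square in $\ZZ_p$. Hence this eigenlattice has an orthonormal basis. The corresponding part of $M_i\otimes\ZZ_p$ is an orthogonal sum of copies of $H_{w^p}\otimes\ZZ_p$, which is free of rank one over $\mathcal O_1\otimes\ZZ_p$. This completes the proof of $(\ast)$.

By a) and $(\ast)$, the Hermitian spaces $W_{1,a}$ and $W_{2,a}$ are isometric at all places. By the Hasse principle for Hermitian forms \cite{La} there is an isometry $\iota:M_1\otimes\QQ\to M_2\otimes\QQ$.

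Fix $a$. The real structure acts antilinearly on $W_{i,a}$. Choose a $k_a$-basis fixed by it. Let $e_i$ be the exterior product of this basis and let $b_i$ be the determinant of $\beta$ in it. The top exterior power of the $\mathcal O_a$-lattice $M_i\cap W_{i,a}$ is $\ida_ie_i$ for a fractional ideal $\ida_i=\bar\ida_i$. Put $\varepsilon=b_1/b_2$. The existence of $\iota$ shows that $\varepsilon$ is a norm, and so it is totally positive. The local isometries give $b_1\ida_1\bar\ida_1=b_2\ida_2\bar\ida_2$, that is
\begin{equation}\label{ideal}
(\varepsilon)=(\ida_2\ida_1^{-1})^2 .
\end{equation}
The $k_a$-bilinear form $\beta(cx,y)$ has the determinant $b_i$ in the chosen basis, and its trace is $Q$. By a) and (\ref{Leibniz}) one has $\delta(M_1)=\delta(M_2)$. Hence $\varepsilon$ is a square in $\QQ^{ab}$. Since $ap$ is odd and square free, every extension of $k_a$ of degree at most two inside $\QQ^{ab}$ has the form $k_a(\sqrt\rho)$ with a square free integer $\rho$ prime to $ap$. Thus $\varepsilon=\rho y^2$ with $y\in k_a$. The prime divisors of $\rho$ are unramified in $k_a$, so (\ref{ideal}) forces $\rho=\pm1$. Then $\bar y=\pm y$, and the positivity of $\varepsilon$ gives $y\bar y=\varepsilon$. Moreover $(y)=\ida_2\ida_1^{-1}$. Therefore $e_1\mapsto ye_2$ is an isometry of $\ida_1e_1$ onto $\ida_2e_2$.

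Every element of $k_a$ of norm one is the determinant of a unitary transformation. So we can change $\iota$ in such a way that it induces this isometry of the exterior powers for each $a$. Identify the two rational spaces by $\iota$. Then the determinants of an isometry $M_1\otimes\ZZ_\ell\to M_2\otimes\ZZ_\ell$ are units, and by $(\ast)$ they can be made equal to 1. Thus $M_2$ is obtained from $M_1$ by a finite adelic point of the group $\prod_a{\rm SU}(W_{1,a})$. This group is simply connected, and by d) none of its factors has a compact group of real points. By the strong approximation theorem \cite[Theorem 7.12]{PR} its rational points are dense in its finite adelic points. Since the stabilizer of $M_1$ is open, there is a rational point which takes $M_1$ to $M_2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Topological equivalence}

\begin{theorem}\label{main}
For every $n\ge13$ there exist two topologically equivalent real polynomials in $n$ variables with isolated critical points at the origin, one of multiplicity $2$ and corank $n-2$, the other of multiplicity $3$ and corank $n$.
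\end{theorem}

\begin{proof}
Let $e$ be a sufficiently large prime and $d=3e$. Choose a prime $m\equiv11\bmod12$ with $d^2<m<2d^2$, and put $N=3me$. We apply Theorem~\ref{theo2} twice, with the same $S$ and $j_P$, to get two polynomials $G_1$ and $G_2$. The set $S$ consists of two groups of points, one for $K=m$ and one for $K=me$. Each group is described by four integers $a$, $b$, $A$, $B$, with $a$ and $b$ even:
$$
\begin{array}{c|c|c|c}
\mbox{number of points} & j_P & K_P\mbox{ for }G_1 & K_P\mbox{ for }G_2\\ \hline
a & 2 & 3K & K\\
b & 1 & 3K & K\\
9a+3b & 0 & K & 3K\\
A-a-b & 0 & K & K\\
B-14a-4b & 0 & 3K & 3K
\end{array}
$$
The sum of $3^{j_P}$ over the points with a given exponent is the same for $G_1$ and $G_2$. The numbers of points with given $j_P$ and $K_P$ agree modulo 2. Therefore
\begin{equation}\label{GG}
\begin{array}{c}
\sigma_k(G_1)=\sigma_k(G_2)\quad\mbox{for }\gcd(k,6)=1,\\[2pt]
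\delta(G_1)=\delta(G_2),\qquad r(G_1)\equiv r(G_2)\bmod2 .
\end{array}
\end{equation}
A group contributes $A\Lambda_K+B\Lambda_{3K}$ to $r(G_2)$, $(8a+2b)\Lambda_K+2a\Lambda_{3K}$ to $r(G_1)-r(G_2)$, and $A+B+10a+2b$ to $\sum4^{j_P}$.

We want to have $r(f+G_1)=r(g+G_2)$. By Theorem~\ref{theo1} it is enough that
$$
R\cdot\big(r(G_1)-r(G_2)\big)=4\Lambda_m\,r(G_2).
$$
Mark the integers of the group $K=me$ by primes and put $\mu_0=(5m+1)(3m-1)$. The coefficients of $\Lambda_m$, $\Lambda_{3m}$, $\Lambda_{me}$ and $\Lambda_{3me}$ give the equations
\begin{eqnarray*}
(m-1)(8a+2b)&=&4(1+mA),\\
m(5m-1)(8a+2b)+2a\mu_0&=&4mB,\\
(m-1)(8a'+2b')&=&4mA',\\
m(5m-1)(8a'+2b')+2a'\mu_0&=&4(\kappa+mB').
\end{eqnarray*}
The first three are satisfied by
$$
\begin{array}{llll}
a=2m, & b=2m-2, & A=5m-6, & B=40m^2-12m,\\
a'=2i, & b'=48m-8i, & A'=24(m-1), &
\end{array}
$$
for any integer $i$. Let $\chi=((d-1)^6-1)/d$. Then
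$$
\kappa=\chi-(40m^2+137m-34)-4i-B',
$$
and the fourth equation becomes
\begin{equation}\label{last}
(m-1)B'=24(5m-1)m^2+(\mu_0+4)i+40m^2+137m-34-\chi .
\end{equation}
Modulo $m-1$ the right hand side is $16i+239-\chi$. The number $\chi$ is odd and $\gcd(16,m-1)=2$. Hence there is an $i$ with $5m\le i\le6m$ for which (\ref{last}) defines an integer $B'$. Since $0<\chi<d^5<m^3$, one has $100m^2<B'<300m^2$ for large $e$. So all the numbers of points in the table are non-negative. The sum $\sum4^{j_P}$ is $O(m^2)=O(d^4)$. For large $e$, therefore, $S$ has at most $\lfloor d/25\rfloor^5$ elements and $\kappa>0$.

Let us check the assumptions of Theorem~\ref{theo3} for the polynomials $f+G_1$ and $g+G_2$ in 12 variables.

\smallskip
a) The divisors $r$ coincide by construction. The numbers $\sigma_k$ vanish for $3\,|\,k$ and coincide for the other odd $k$ by Theorem~\ref{theo1} and (\ref{GG}). The divisors $\delta$ coincide by (\ref{Leibniz}), Theorem~\ref{theo1} and (\ref{GG}), since $r(f)\equiv r(g)\bmod2$.

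\smallskip
b) By Theorems~\ref{theo1} and \ref{theo2} both lattices are odd at 3 and at $m$. They are even at $e$, since $\ZZ/e$ acts trivially on $H_f$ and $H_g$.

\smallskip
c) Let $r^{(\ell)}$ be obtained from the common divisor $r$ by omitting the terms $\Lambda_j$ with $\ell\,|\,j$. This operation is multiplicative. For $j\ell\,|\,N$, the difference $\nu(j)-\nu(j\ell)$ is the multiplicity of a primitive $j$th root of unity in $r^{(\ell)}$. From $r=r(g)r(G_2)$ one gets
\begin{eqnarray*}
r^{(3)}&=&-(5\Lambda_m-1)(1+A\Lambda_m+A'\Lambda_{me}),\\
r^{(m)}&=&-(\Lambda_3-1)(1+\kappa\Lambda_{3e}),\\
r^{(e)}&=&r(g)\,(1+A\Lambda_m+B\Lambda_{3m}).
\end{eqnarray*}
Up to sign, each of these is a product of two non-zero effective divisors supported on the roots of unity of degree $N/\ell$, and the second factor contains $\Lambda_{N/\ell}$. So all the required multiplicities are non-zero.

\smallskip
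d) Let $\eta$ be a primitive cube root of unity. By Theorem~\ref{theo1}, the eigenspace of $\eta$ for $g$ has the same signature as that for $f$, and its dimension is greater by 4. Hence it is indefinite. Every root of unity of degree $N$ is an eigenvalue for $G_2$, because $B'>0$. Thus all the eigenspaces for $g+G_2$ are indefinite.

\smallskip
By Theorem~\ref{theo3}, for a prime $p\equiv1\bmod4N$ the polynomials
\begin{equation}\label{pair}
f+G_1+w^p\qquad\mbox{and}\qquad g+G_2+w^p
\end{equation}
in 13 variables have isomorphic integral Seifert forms. This remains true after adding cubes of $n-13$ new variables to both. By \cite{Du, Ka} their links are isotopic, and by the conic structure theorem \cite{Mi} the germs are topologically equivalent. The quadratic part of the first polynomial is $x_4^2+x_5^2$. The second one has multiplicity 3.
\end{proof}

\begin{remarks}
{\bf 1.} By \cite{Sam}, a non-zero difference of coranks cannot be smaller than 2. Theorem~\ref{main} shows that, on coranks at least 11, any topologically invariant function of the corank alone depends only on its parity.

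\noindent {\bf 2.} The initial forms of the polynomials (\ref{pair}) are $x_4^2+x_5^2$ and $x_2^2x_3+x_4^2x_5+x_6^3$. Their Milnor fibres are homotopy equivalent to a circle and to a wedge of two 4-spheres. So the conjecture of \cite{BFLN} on the topological invariance of the homotopy type of the Milnor fibre of the initial form, disproved in \cite{O1} in a very large dimension, fails already in 13 variables.
\end{remarks}

%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{Ar} V.~I.~Arnold (ed.): Arnold's problems. Springer, Berlin; PHASIS, Moscow, 2004.

\bibitem{BFLN} N.~Budur, J.~Fern\'andez de Bobadilla, Q.~T.~L\^e, H.~D.~Nguyen: Cohomology of contact loci. J. Differential Geom. {\bf 120} (2022), 389--409.

\bibitem{CR} C.~W.~Curtis, I.~Reiner: Methods of representation theory, Vol.~I. Wiley, New York, 1981.

\bibitem{DM} Ph.~Du Bois, F.~Michel: The integral Seifert form does not determine the topology of plane curve germs. J. Algebraic Geom. {\bf 3} (1994), 1--38.

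\bibitem{Du} A.~H.~Durfee: Fibered knots and algebraic singularities. Topology {\bf 13} (1974), 47--59.

\bibitem{Io} I.~N.~Iomdin: Complex surfaces with a one-dimensional set of singularities. Siberian Math. J. {\bf 15} (1974), 748--762.

\bibitem{Ka} M.~Kato: A classification of simple spinnable structures on a 1-connected Alexander manifold. J. Math. Soc. Japan {\bf 26} (1974), 454--463.

\bibitem{La} W.~Landherr: \"Aquivalenz Hermitescher Formen \"uber einem beliebigen algebraischen Zahlk\"orper. Abh. Math. Sem. Univ. Hamburg {\bf 11} (1936), 245--248.

\bibitem{Mi} J.~Milnor: Singular points of complex hypersurfaces. Ann. of Math. Studies 61, Princeton Univ. Press, 1968.

\bibitem{Ne} A.~N\'emethi: The real Seifert form and the spectral pairs of isolated hypersurface singularities. Compositio Math. {\bf 98} (1995), 23--41.

\bibitem{O1} OpenAI: Ambiently homeomorphic isolated hypersurfaces of multiplicities two and three. Preprint, September 2026, github.com/openai/math.

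\bibitem{O2} OpenAI: Ambiently homeomorphic isolated hypersurface germs in $\CC^4$ with multiplicities four and five. Preprint, September 2026, github.com/openai/math.

\bibitem{OR} P.~Orlik, R.~Randell: The monodromy of weighted homogeneous singularities. Invent. Math. {\bf 39} (1977), 199--211.

\bibitem{PR} V.~Platonov, A.~Rapinchuk: Algebraic groups and number theory. Academic Press, Boston, 1994.

\bibitem{Sak} K.~Sakamoto: The Seifert matrices of Milnor fiberings defined by holomorphic functions. J. Math. Soc. Japan {\bf 26} (1974), 714--721.

\bibitem{Sam} J.~E.~Sampaio: On the Arnold corank, the Zariski multiplicity, and the tangent Milnor fiber problems. arXiv:2610.19357.

\bibitem{Si} D.~Siersma: The monodromy of a series of hypersurface singularities. Comment. Math. Helv. {\bf 65} (1990), 181--197.

\bibitem{St} J.~H.~M.~Steenbrink: Intersection form for quasi-homogeneous singularities. Compositio Math. {\bf 34} (1977), 211--223.

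\bibitem{Va} U.~Varolgunes: Seifert form of chain-type invertible singularities. Kyoto J. Math. {\bf 63} (2023).

\end{thebibliography}

\end{document}
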